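# Large-data well-posedness and long-time behaviour for the hard-sphere Enskog equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Enskog equation for hard spheres is globally well posed for large data, on the torus and in the whole space. Velocities are unbounded and collisions occur exactly at contact. The data need finite mass, energy and entropy, and on the torus a third velocity moment. Solutions conserve energy, depend Lipschitz-continuously on the data, and remain smooth if they are smooth initially. For a constant correlation factor we also determine the long-time behaviour. On the torus every such solution approaches equilibrium strongly, with no loss of energy. In the whole space, solutions with finite moment of inertia scatter.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$ or $\mathbb T=(\mathbb R/\ell\mathbb Z)^3$ with $\ell>2$. Take the diameter of the spheres as the unit of length. The Enskog equation for a density $f(t,x,v)\ge0$ is

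$$
\partial_tf+v\cdot\nabla_xf=\int_{\mathbb R^3\times S^2}q_+\Big[\chi_f(x-\tfrac n2)f(x,v')f(x-n,u')-\chi_f(x+\tfrac n2)f(x,v)f(x+n,u)\Big]du\,dn, \tag{E}
$$

where

$$q=(v-u)\cdot n,\qquad v'=v-qn,\qquad u'=u+qn.$$

The correlation factor is a function of the coarse-grained density at the point of contact:

$$\chi_f=Y(\eta*\rho),\qquad \rho=\int f\,dv,\qquad 0\le Y\in C^\infty([0,\infty)),\qquad 0\le\eta\in C_c^\infty(\Omega).$$

No growth or monotonicity condition is imposed on $Y$. The case $Y\equiv1$ is the classical Boltzmann–Enskog equation.

### Previous results

For small data, existence, uniqueness, stability and asymptotics were studied by Toscani and Bellomo [19], Cercignani [4] and Ha [11]. For large data, the DiPerna–Lions method [7] gives existence without uniqueness. This is due to Arkeryd and Cercignani [2] in a periodic box, and to Polewczak [17] and Esteban and Perthame [8] for certain density-dependent factors.

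The strongest large-data uniqueness theorem I know is Arkeryd's [1], for a constant factor. In $\mathbb R^3$ it gives existence, uniqueness and regularity when all velocity moments are finite. In a periodic box it is restricted to bounded velocities.

Friesen, Rüdiger and Sundar [9], whose paper is the starting point of this one, replace the contact condition by a smooth spatial kernel. They prove uniqueness and stability for that model, including long-range collision kernels. For hard potentials their result assumes exponential moment bounds on both solutions. For the Boltzmann equation, where the diameter is zero, a recent preprint [16] gives nonuniqueness on the torus, even among conservative solutions with integrable collision terms.

### Results

Write $\langle v\rangle=(1+|v|^2)^{1/2}$, and let $L^1_k$ have the norm $\|h\|_k=\int\langle v\rangle^k|h|\,dx\,dv$. Put $k_0=2$ on $\mathbb R^3$ and $k_0=3$ on $\mathbb T$. A datum $f_0\ge0$ is *admissible* if

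$$\|f_0\|_{k_0}+\int f_0\log^+f_0<\infty. \tag{1.1}$$

A *solution* on $[0,T]$ is a nonnegative $f\in C([0,T];L^1)$ such that:

- $\|f(t)\|_2\le\|f(0)\|_2<\infty$ for all $t$;
- the gain and loss terms belong to $L^1([0,T]\times\Omega\times\mathbb R^3)$;
- (E) holds in distributions.

We call the integral of the loss term the *number of collisions*.

**Theorem 1 (well-posedness).** Every admissible datum has exactly one global solution. It conserves mass, momentum and energy. For each $T<\infty$:

(a) The number of collisions on $[0,T]$ is bounded in terms of $T$, $\|f_0\|_2$ and $\int f_0\log^+f_0$.

(b) If $k\ge3$ is an integer and $\|f_0\|_k<\infty$, then $\sup_{t\le T}\|f(t)\|_k<\infty$.

(c) Two such solutions satisfy
$$\sup_{t\le T}\|f(t)-g(t)\|_2\le C\|f_0-g_0\|_2.$$
The constant is uniform over any family of data on which (1.1) is bounded and $\int_{|v|>R}|v|^2f_0\to0$ uniformly as $R\to\infty$.

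Let $\mathcal W$ be the space of functions with $\|\partial^\alpha_{x,v}h\|_k<\infty$ for all $\alpha$ and $k$. A *mild solution* is a function $g\ge0$ with $\|g(t)\|_2\le\|g(0)\|_2$ such that, along almost every free trajectory, the gain and loss terms are locally integrable in time and the integrated form of (E) holds. This is the weak notion of solution used in DiPerna–Lions theory.

**Theorem 2 (regularity).** If $0\le f_0\in\mathcal W$, then $f\in C^\infty([0,\infty);\mathcal W)$. Every mild solution with datum $f_0$ equals $f$.

**Theorem 3 (scattering).** Let $\Omega=\mathbb R^3$ and $Y\equiv1$. Let $f_0$ be admissible with $\int|x|^2f_0<\infty$. Then the number of collisions on $[0,\infty)$ is finite, and for some $f_\infty\in L^1_2$,
$$\|f(t,x,v)-f_\infty(x-tv,v)\|_2\to0\qquad(t\to\infty).$$

**Theorem 4 (equilibrium).** Let $\Omega=\mathbb T$ and $Y\equiv1$. Let $f_0$ be admissible with mass $m>0$. Let $\mathcal M_0(v)$ be the Maxwellian of mass one with the same momentum and energy per unit mass as $f_0$. With $B$ the unit ball, define the set of equilibria
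$$\mathcal E=\Big\{\rho(x)\mathcal M_0(v):\ \rho>0,\ \int\rho=m,\ \log\rho+\mathbf 1_B*\rho\ \text{is constant}\Big\}.$$
Then $\operatorname{dist}_{L^1_2}(f(t),\mathcal E)\to0$ as $t\to\infty$. If the packing fraction $\pi m/(6\ell^3)$ is at most $1/5$, then $\|f(t)-m\ell^{-3}\mathcal M_0\|_2\to0$.

To my knowledge, large-data uniqueness, regularity and convergence to equilibrium on the torus are new even for $Y\equiv1$. In $\mathbb R^3$, the new points are well-posedness at finite energy, the density-dependent factor, and large-data scattering. I do not treat factors depending on the pointwise density, the revised Enskog equation [3], or the long-range kernels of [9]. I do not know whether the third moment on the torus is necessary.

### Method

Two free spheres in $\mathbb R^3$ meet at most once, a fact already used in [1, 4]. We use a version on time windows of length about $1/\langle v\rangle$, which also works on the torus.

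On each window we estimate the solution *backward* in time, using only the positivity of the gain term. This bounds the variation of $f$ along free trajectories by its moments, and leads to an a priori bound on the number of collisions. For the difference of two solutions, positivity fails by a defect that energy conservation controls. The same backward estimate then gives stability and regularity.

## 2. Crossing estimates

Write $D=\partial_t+v\cdot\nabla_x$, $z=(x,v)$ and $h^\#(t,z)=h(t,x+tv,v)$. Abbreviate

$$h_*=h(x+n,u),\qquad h'=h(x,v'),\qquad h'_*=h(x+n,u').$$

The *collision map* $(v,u)\mapsto(v',u')$ changes the sign of $q$. The *exchange map* $(x,n,v,u)\mapsto(x+n,-n,u,v)$ preserves $q$. Both are measure-preserving involutions. A *kernel* is a bounded function $b(t,x,n,v,u)$ invariant under both. With $q_\pm=\max(\pm q,0)$, put

$$Q_b^+(g,h)=\int bq_-g'h'_*\,du\,dn,\qquad Q_b^-(g,h)=\int bq_+gh_*\,du\,dn,\qquad Q_b=Q_b^+-Q_b^-,$$

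$$Lh=\int q_+h_*\,du\,dn,\qquad \mathcal C[F]=\int q_+F\,dx\,dv\,du\,dn.$$

The two involutions give

$$
\int\phi\,Q_b^-(g,h)=\mathcal C[bgh_*\phi]=\mathcal C[bhg_*\phi_*],\qquad
\int\phi\,Q_b^+(g,h)=\mathcal C[bgh_*\phi']=\mathcal C[bhg_*\phi'_*]. \tag{2.1}
$$

In particular, $\int Q_b(g,h)\,dv=0$.

Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$. For $1\le j\le\infty$ let $\zeta_j=\zeta((|v|^2+|u|^2)/j^2)$. Then

$$1-\zeta_j\le 2\langle v\rangle\langle u\rangle/j. \tag{2.2}$$

A *$j$-solution* is defined like a solution, for the equation

$$Df=Q_{b_f}(f,f),\qquad b_f=\chi_f(t,x+\tfrac n2)\,\zeta_j.$$

The case $j=\infty$ is (E). Every $j$-solution conserves mass.

Constants may depend on $\ell$, $Y$, $\eta$ and a bound $E$ for $\|f(0)\|_2$. They do not depend on $j$ unless this is stated. We have $0\le\chi_f\le\bar b$ for such a constant $\bar b$, and $\|\chi_f-\chi_g\|_\infty\le C\|f-g\|_0$.

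Set $\kappa=0$ on $\mathbb R^3$ and $\kappa=1/(\ell-2)$ on $\mathbb T$. If $h$ and $Dh$ are integrable over $I=[t_0,t_1]$, we take $h^\#$ absolutely continuous in $t$ and define

$$V_Ih(z)=|h^\#(t_0,z)|+\int_I\big(|\partial_th^\#|+\kappa\langle v\rangle|h^\#|\big)dt,\qquad \|h\|_{k,I}=\int\langle v\rangle^kV_Ih\,dz.$$

Note that $\sup_I|h^\#|\le V_Ih=V_I|h|$, and that $V_Jh\le V_Ih$ for intervals $J\subset I$.

Let $\Gamma_J(z)$ be the set of $z_*=(y,u)$ such that $y+tu=x+tv+n$ for some $t\in J$ and $n\in S^2$.

**Lemma 2.1.** For every interval $J\subset I$,

$$\int_J(L|h|)^\#(t,z)\,dt\le\int_{\Gamma_J(z)}V_Jh\,dz_*+\kappa|v|\int_J\|h(t)\|_0\,dt\le\|h\|_{0,I}\big(1+\kappa\langle v\rangle|J|\big).$$

*Proof.* For fixed $z$ and $u$, the map $(t,n)\mapsto y=x+t(v-u)+n$ has Jacobian $|q|$. The area formula gives

$$\int_J(L|h|)^\#(t,z)\,dt=\int\sum_i|h^\#(s_i,z_*)|\,dz_*, \tag{2.3}$$

where $s_1<s_2<\cdots$ are the times in $J$ at which $y-x-t(v-u)$ enters the unit ball. In $\mathbb R^3$ there is at most one such time. On $\mathbb T$ we have $(s_i-s_{i-1})^{-1}\le\kappa|v-u|$, so for $i\ge2$,

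$$|h^\#(s_i)|\le\int_{s_{i-1}}^{s_i}\big(|\partial_th^\#|+\kappa|v-u||h^\#|\big)dt.$$

Bound $|h^\#(s_1)|$ by the value at the left end of $J$ plus the variation up to $s_1$. Summing and using $|v-u|\le|v|+\langle u\rangle$ proves the first inequality. The second follows from the properties of $V_I$. ∎

**Lemma 2.2.** Let $\lambda\ge0$. Let $\nu\ge0$ satisfy $\int_J\nu\le M(1+\lambda|J|)$ for all intervals $J\subset I=[t_0,t_1]$. For an absolutely continuous $p\ge0$ put $Vp=p(t_0)+\int_I(|\dot p|+\lambda p)$.

(a) We have $\int_I\nu p\le4M\,Vp$.

(b) If $\dot p\ge-\nu p-r$ with $r\ge0$, then $Vp\le C_M\big(p(t_1)+\int_Ir+\lambda\int_Ip\big)$.

*Proof.* Divide $I$ into $K=\max(1,\lceil\lambda|I|\rceil)$ equal consecutive intervals $J_i$. Then $\lambda|J_i|\le1$, so $\int_{J_i}\nu\le2M$. If $K\ge2$, also $|J_i|^{-1}\le2\lambda$. Hence $\sum_i\sup_{J_i}p\le2Vp$, which proves (a).

In (b), for $s\le t$ we have
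$$p(s)\le e^{\int_s^t\nu}\Big(p(t)+\int_s^tr\Big).$$
For $s\in J_i$ with $i<K$, average over $t\in J_{i+1}$. For $s\in J_K$, take $t=t_1$. This gives
$$\int_I\nu p\le2Me^{3M}\Big(p(t_1)+2\int_Ir+2\lambda\int_Ip\Big).$$
Finally, $p(t_0)+\int_I|\dot p|=p(t_1)+2\int_I(\dot p)_-\le p(t_1)+2\int_I(\nu p+r)$. ∎

Lemmas 2.1 and 2.2(a), with $\lambda=\kappa\langle v\rangle$, give

$$\int_I\mathcal C[|g||h_*|]\,dt\le4\|g\|_{0,I}\|h\|_{0,I}. \tag{2.4}$$

Using exit times gives the same bound with $q_-$ in place of $q_+$. Since $\langle v'\rangle\le\langle v\rangle\langle u\rangle$, we also get

$$\int_I\|Q_b^\pm(g,h)\|_k\,dt\le4\|b\|_\infty\|g\|_{k,I}\|h\|_{k,I}. \tag{2.5}$$

## 3. The number of collisions and the moments

In this section $f$ is a $j$-solution on $[0,T]$. For $I=[t_0,t_1]\subset[0,T]$ put $N(I)=\int_I\mathcal C[b_fff_*]\,dt$.

**Lemma 3.1 (backward estimate).** Suppose $N(I)\le N$. Then

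$$\int_J(Lf)^\#dt\le2(E+N)\big(1+\kappa\langle v\rangle|J|\big)\qquad(J\subset I), \tag{3.1}$$

$$V_If(z)\le C_N\Big(f^\#(t_1,z)+\kappa\langle v\rangle\int_If^\#(t,z)\,dt\Big), \tag{3.2}$$

$$\|f\|_{k,I}\le C_N\Big(\|f(t_1)\|_k+\kappa\int_I\|f(t)\|_{k+1}\,dt\Big). \tag{3.3}$$

The constant $C_N$ does not depend on $|I|$. Terms containing $\kappa$ are omitted when $\kappa=0$.

*Proof.* We have $\int_I\|Df\|_0\le2N$ and $\|f(t)\|_1\le E$, so Lemma 2.1 gives (3.1). Since $Df\ge-\bar b\,fLf$, Lemma 2.2(b) with $r=0$ gives (3.2). Integration gives (3.3). ∎

Call a family $\mathcal K$ of nonnegative functions *$k$-tight* if the following hold uniformly for $g\in\mathcal K$:

- $\|g\|_k+\kappa\|g\|_{k+1}$ is bounded;
- $\int_{|v|>R}\langle v\rangle^kg\to0$ as $R\to\infty$;
- $\int_Ag\to0$ as the measure of $A$ tends to $0$.

**Lemma 3.2.** Let $\mathcal K$ be $k$-tight and let $N,\varepsilon>0$. There is $\tau>0$ with the following property. If $|I|\le\tau$, $N(I)\le N$ and $f(t)\in\mathcal K$ on $I$, then
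$$\int_I\big(L(\langle\cdot\rangle^kf)\big)^\#(t,z)\,dt\le\varepsilon\langle v\rangle.$$

*Proof.* By Lemma 2.1 and (3.2), the left side is at most
$$C\int_{\Gamma_I(z)}\langle u\rangle^kf^\#(t_1,z_*)\,dz_*+C\tau\langle v\rangle.$$
If $|v|>R$, the first term is at most $C\langle v\rangle/R$. For any $v$, the part of it with $|u|>R$ is small when $R$ is large.

Now let $|v|,|u|\le R$ and $z_*\in\Gamma_I(z)$. Then $y+t_1u$ lies within $2R\tau$ of the unit sphere centred at $x+t_1v$. For $R\tau\le1$, these $z_*$ form a set of measure at most $CR^4\tau$. Choose $R$ large and then $\tau$ small. ∎

**Proposition 3.3 (collision bound).** If $\int f(t)\log^+f(t)\le H$ on $[0,T]$, then $N(I)\le C_H(1+|I|)$ for all $I\subset[0,T]$.

*Proof.* The bounds $E$ and $H$ define a $0$-tight family. Take $\tau\le1$ from Lemma 3.2 with $k=0$ and $N=1$. If $|I|\le\tau$ and $N(I)\le1$, then
$$N(I)\le\bar b\int\Big(\sup_If^\#\Big)\int_I(Lf)^\#dt\,dz\le\bar b\,\varepsilon\|f\|_{1,I}\le C\varepsilon,$$
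by (3.3). Choose $\varepsilon$ so that $C\varepsilon\le\frac12$. The function $t\mapsto N([t_0,t])$ is continuous and starts at $0$. Hence $N(I)\le\frac12$ for every interval with $|I|\le\tau$. ∎

**Proposition 3.4 (moments).** Suppose $N([0,T])\le N$, and write $f_0=f(0)$.

(a) For integers $k\ge3$, $\sup_{t\le T}\|f(t)\|_k$ is bounded in terms of $k$, $N$, $T$ and $\|f_0\|_k$.

(b) If $\|f_0\|_{k_0}<\infty$, then momentum and energy are conserved. Moreover, with $C=C(N,T,\|f_0\|_{k_0})$,
$$\|f\|_{2,[0,T]}\le C,\qquad \int(|v|^2-R^2)_+f(t)\le\int(|v|^2-R^2)_+f_0+CR^{-2}.$$

*Proof.* Let $\Phi\ge0$ be convex on $[0,\infty)$, with $\Phi(0)=0$, and affine for large arguments. Then $\Phi(|v|^2)$ is a nonnegative multiple of $|v|^2$ plus a bounded function. Apply the energy inequality to the first part and (2.1) to the second. Since $\Phi$ is superadditive, we obtain

$$\int\Phi(|v|^2)f(t)\le\int\Phi(|v|^2)f_0+\frac{\bar b}2\int_0^t\mathcal C[ff_*K_\Phi]\,ds, \tag{3.4}$$

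where $K_\Phi=\Phi(|v|^2+|u|^2)-\Phi(|v|^2)-\Phi(|u|^2)\ge0$.

(a) Take $\Phi'(0)=0$ and $\Phi''(s)=s^{k/2-2}\mathbf 1_{s<R^2}$. Put $\psi=\min(|v|,R)$. Then $\Phi(|v|^2)$ is comparable to $|v|^2\psi^{k-2}$, uniformly in $R$, and
$$K_\Phi=\int_0^{|v|^2}\!\!\int_0^{|u|^2}\Phi''(s_1+s_2)\,ds_2\,ds_1.$$

For $k=3$ this gives $K_\Phi\le2\psi\psi_*^2$. By (2.4), (3.2) and (3.3), the last term of (3.4) is at most
$$C\|f\|_{1,[0,t]}\|\psi^2f\|_{0,[0,t]}\le C\Big(1+\int_0^t\!\!\int\langle v\rangle\psi^2f\Big)\le C\Big(1+\int_0^t\!\!\int\Phi(|v|^2)f\Big).$$
Apply Gronwall's lemma and let $R\to\infty$.

For $k\ge4$ we have $K_\Phi\le\langle v\rangle^{k-2}\langle u\rangle^{k-2}$. The last term of (3.4) is then at most $C\|f\|_{k-2,[0,T]}^2\le C\sup_t\|f(t)\|_{k-1}^2$. Induction on $k$ completes (a).

(b) The bound on $\|f\|_{2,[0,T]}$ follows from (3.3), together with (a) on the torus. By (2.5) we may then test the equation with $v$ and $|v|^2$, which gives conservation. Finally take $\Phi(s)=(s-R^2)_+$. Then
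$$K_\Phi\le\min(|v|^2,|u|^2)\,\mathbf 1_{|v|^2+|u|^2>R^2}\le2|v|^2|u|^2R^{-2},$$
and (3.4) and (2.4) give the tail bound. ∎

## 4. Stability and uniqueness

The next lemma combines the backward estimate with the weighted $L^1$ cancellation familiar from the homogeneous Boltzmann equation [14, 15].

**Lemma 4.1.** Let $k\ge2$ and let $0\le b\le\bar b$ be a kernel. Let $a(t,x,v)\ge0$ satisfy, for intervals $J\subset[0,T]$,

$$\int_J(La)^\#dt\le M\big(1+\kappa\langle v\rangle|J|\big),\qquad \int_J\big(L(\langle\cdot\rangle^ka)\big)^\#dt\le\omega(|J|)\langle v\rangle, \tag{4.1}$$

where $\omega(\tau)\to0$ as $\tau\to0$. Suppose that $\|h\|_{k,[0,T]}<\infty$ and
$$Dh=Q_b(h,a)+Q_b(a,h)+F,\qquad F\in L^1([0,T];L^1_k).$$
Then, for $t\le T$ and with $C=C(k,\bar b,M,\omega,T)$,
$$\|h(t)\|_k+\|h\|_{k-1,[0,t]}\le C\Big(\|h(0)\|_k+\int_0^t\|F\|_k\,ds\Big).$$

*Proof.* Let $I=[t_0,t_1]$ be a short interval, with $|I|\le1$. Put $A=\|h(t_0)\|_k+\int_I\|F\|_k$, $p=|h|$ and $\nu=\int bq_+a_*\,du\,dn$. Multiplying the equation by $\operatorname{sgn}h$ gives

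$$Dp=S-\nu p-r,\qquad S=Q_b^+(p,a)+Q_b^+(a,p)+Q_b^-(a,p)+|F|, \tag{4.2}$$

with a defect $r$ satisfying $0\le r\le2S$.

Let $w=\langle v\rangle^k$. By (2.1),
$$\int w(S-\nu p)=\mathcal C\big[b\,p\,a_*(w'+w'_*+w_*-w)\big]+\|F\|_k.$$
Conservation of energy in a collision gives $w'+w'_*\le(\langle v\rangle^2+\langle u\rangle^2)^{k/2}$. Therefore
$$w'+w'_*+w_*-w\le C_k\langle v\rangle^{k-2}\langle u\rangle^k.$$
The function $w\nu p$ is integrable by Lemma 2.2(a). The last inequality and (4.1) then show that $wS$, and hence $wr$, is integrable. Integrating (4.2) against $w$ and using (4.1) gives

$$\sup_I\|h\|_k+\int_I\|r\|_k\,dt\le2A+C\omega(|I|)\|h\|_{k-1,I}. \tag{4.3}$$

On the other hand, $S\ge0$, so $Dp\ge-\nu p-r$. Lemma 2.2(b), integrated against $\langle v\rangle^{k-1}$, gives

$$\|h\|_{k-1,I}\le C\Big(\|h(t_1)\|_{k-1}+\int_I\|r\|_{k-1}\,dt+\kappa\int_I\|h\|_k\,dt\Big). \tag{4.4}$$

The right side of (4.4) is bounded by a constant times the left side of (4.3). If $|I|$ is small, we can absorb the last term of (4.3). This gives $\sup_I\|h\|_k+\|h\|_{k-1,I}\le CA$. Iterate over consecutive intervals. ∎

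**Proposition 4.2.** Let $f$ be a $j$-solution and $g$ a $j'$-solution on $[0,T]$, with $j\le j'$ and data in $L^1_{k_0}$. Then

$$\sup_{t\le T}\|f-g\|_2+\|f-g\|_{1,[0,T]}\le C\Big(\|f_0-g_0\|_2+j^{-1}\|g\|_{3,[0,T]}^2\Big).$$

The last term is omitted if $j=j'$. The constant depends only on $T$, on a bound for the two collision numbers, and on a $2$-tight family containing all $f(t)$ and $g(t)$.

Such a family always exists. In particular, solutions with data in $L^1_{k_0}$ are unique.

*Proof.* The sets $\{f(t)\}$ and $\{g(t)\}$ are compact in $L^1$, hence uniformly integrable. By Proposition 3.4 they are $2$-tight.

Put $h=f-g$ and $a=(f+g)/2$. Then
$$Dh=Q_{b_f}(h,a)+Q_{b_f}(a,h)+F,\qquad F=Q_{b_f-b_g}(g,g).$$
Lemmas 3.1 and 3.2 give (4.1) with $k=2$. Proposition 3.4 gives $\|h\|_{2,[0,T]}<\infty$.

Let $\gamma_k(t)=\mathcal C[gg_*\langle v\rangle^k\langle u\rangle^k]$. By (2.2),
$$\|F\|_2\le C\gamma_2\|h\|_0+Cj^{-1}\gamma_3,$$
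and the second term is absent if $j=j'$. By (2.4), $\int_0^T\gamma_k\le4\|g\|_{k,[0,T]}^2$. Lemma 4.1 and Gronwall's lemma give the estimate. ∎

## 5. Propagation of regularity

**Proposition 5.1.** If $f$ is a $j$-solution on $[0,T]$ and $f(0)\in\mathcal W$, then $f\in C^\infty([0,T];\mathcal W)$.

*Proof.* By Proposition 3.4 and (3.3), for every $k$ the norm $\|f\|_{k,[0,T]}$ is finite and $\{f(t)\}$ is $k$-tight.

For $\xi=(y,c)\in\mathbb R^6$ with $|\xi|\le1$, define the Galilean shift
$$Gh(t,x,v)=h(t,x+y+tc,v+c).$$
Let $G$ act on kernels in the same way, shifting both $v$ and $u$ by $c$. Then $(Gh)^\#(t,z)=h^\#(t,z+\xi)$, $G$ commutes with $D$, and $GQ_b(g,h)=Q_{Gb}(Gg,Gh)$.

Put $\Delta=G-1$ and $b=b_f$. All spatial derivatives of $\chi_f$ are bounded in terms of the mass, so $\|\Delta^ib\|_\infty\le C_i|\xi|^i$. We claim that

$$\|\Delta^lf\|_{k,[0,T]}\le C_{k,l}|\xi|^l\qquad\text{for all }k,l\ge0. \tag{5.1}$$

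The case $l=0$ is known. Assume (5.1) at all orders below $l$. Write $\widetilde Q_b(g,h)=\frac12(Q_b(g,h)+Q_b(h,g))$. The discrete Leibniz rule gives

$$D\Delta^lf=\sum_{i_1+i_2+i_3=l}\frac{l!}{i_1!\,i_2!\,i_3!}\,\widetilde Q_{\Delta^{i_1}b}\big(G^{i_1}\Delta^{i_2}f,\ G^{i_1+i_2}\Delta^{i_3}f\big).$$

The two terms with $i_2=l$ or $i_3=l$ add up to $2\widetilde Q_b(\Delta^lf,a)$, where $a=(f+G^lf)/2$. Since $G$ commutes with $L$, this $a$ satisfies (4.1) for every $k$, uniformly in $\xi$.

By (2.5) and the induction hypothesis, all other terms are $O(|\xi|^l)$ in $L^1([0,T];L^1_k)$ for every $k$. Also $\|\Delta^lf(0)\|_k=O(|\xi|^l)$. Lemma 4.1 proves (5.1).

Replace $\xi$ by $\varepsilon\xi$, divide by $\varepsilon^l$ and let $\varepsilon\to0$. Every directional derivative of $f^\#(t)$, of any order, is then a measure with all velocity moments bounded uniformly in $t$. By polarization the same holds for mixed derivatives. Since the order is arbitrary, $f(t)$ is bounded in $\mathcal W$.

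Sobolev embedding bounds every $\langle v\rangle^k\partial^\alpha f$ pointwise. By the Leibniz rule, $Q_b$ is continuous from $\mathcal W\times\mathcal W$ to $\mathcal W$. Time regularity now follows inductively from the equation. ∎

## 6. Existence

**Lemma 6.1.** Let $j<\infty$, and let $0\le f_0\in L^1$ vanish for $|v|>j$. There is a $j$-solution with datum $f_0$ on some interval $[0,\tau]$, vanishing for $|v|>j$. The time $\tau$ depends only on $j$, $\|f_0\|_0$ and the modulus of uniform integrability of $f_0$.

*Proof.* Let $f^0(t,x,v)=f_0(x-tv,v)$ and $[g]=\int\sup_{t\le\tau}|g^\#|\,dz$. All functions in this proof vanish for $|v|>j$. For $\delta\le1$, let $Z$ be the complete metric space of $g\ge0$ with $g^\#\in L^1(dz;C[0,\tau])$ and $[g-f^0]\le\delta$.

If $j\tau$ is small, the sum in (2.3) has at most one term. As in Lemma 3.2,
$$\int_0^\tau\mathcal C[|g||h_*|]\le[g][h],\qquad \int_0^\tau\mathcal C[|h|f^0_*]\le\omega[h],\qquad \omega=\sup_{|A|\le Cj^4\tau}\int_Af_0.$$
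Define $(\Psi g)^\#(t)=\big(f_0+\int_0^tQ_{b_g}(g,g)^\#ds\big)_+$. For $g,\tilde g\in Z$, these bounds give
$$[\Psi g-f^0]\le C(\omega+\delta^2),\qquad[\Psi g-\Psi\tilde g]\le C(\omega+\delta)[g-\tilde g].$$
Choose $\delta$ and then $\tau$ small. Then $\Psi$ is a contraction of $Z$.

For the fixed point, the loss term vanishes wherever the expression inside $(\cdot)_+$ is negative. That expression is nondecreasing there, so it never becomes negative. The fixed point therefore solves the equation. It conserves energy because velocities are bounded. ∎

We next adapt the Enskog H-theorem [18, 2, 6]. For $0<\varepsilon\le1$ let $\mu=\varepsilon e^{-|v|^2}$, and put

$$H_\varepsilon(f)=\int(f+\mu)\log(1+f/\mu),\qquad W=\frac12\int_\Omega\int_{B}\chi_f(x+\tfrac r2)\rho(x)\rho(x+r)\,dr\,dx,$$

$$\mathcal D=\mathcal C\Big[b_f\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2\Big].$$

We have $0\le W\le C$. The integrand of $H_\varepsilon$ lies between $f\log^+f$ and $C_\varepsilon f(\langle v\rangle^2+\log^+f)$.

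**Lemma 6.2.** Let $j<\infty$. Let $f$ be a $j$-solution that vanishes for $|v|>j$, with $f(0)\in C_c^\infty$. Then

$$H_\varepsilon(f(t))+W(t)+\frac14\int_0^t\mathcal D\le H_\varepsilon(f(0))+W(0)+(C\varepsilon+C_Y)t+R_j(t), \tag{6.1}$$

where $R_j(t)=\frac{\bar b}j\int_0^t\mathcal C[ff_*\langle v\rangle\langle u\rangle]\,ds$, and $C_Y=0$ if $Y$ is constant.

*Proof.* Proposition 5.1 justifies the differentiations. Write $P=ff_*$ and $P'=f'f'_*$. Since $\mu'\mu'_*=\mu\mu_*$,
$$\frac d{dt}H_\varepsilon=\frac12\mathcal C[b_fP\log X],\qquad X=\frac{(f'+\mu')(f'_*+\mu'_*)}{(f+\mu)(f_*+\mu_*)}.$$
We have $PX\le P'+\theta$, where $\theta=f'\mu'_*+\mu'f'_*+f\mu_*$ satisfies $\mathcal C[\theta]\le C\varepsilon$. Using $\log X\le2(\sqrt X-1)$,
$$P\log X\le2\sqrt{P(P'+\theta)}-2P\le P'-P-\tfrac12\big(\sqrt{P'}-\sqrt P\big)^2+2\theta.$$

The collision map and (2.2) give
$$\tfrac12\mathcal C[b_f(P'-P)]=-\tfrac12\int b_f\,qP\le-\tfrac12\int\chi_f(x+\tfrac n2)\,qP+\dot R_j.$$
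The continuity equation for $\rho$ and the divergence theorem in $r$ give
$$\dot W=\tfrac12\int\chi_f(x+\tfrac n2)\,qP+\tfrac12\int_{r\in B}f(x,v)f(x+r,u)\big(\partial_t+\tfrac{v+u}2\cdot\nabla\big)\chi_f(x+\tfrac r2).$$
Here $\partial_t(\eta*\rho)=-\nabla\eta*\int vf\,dv$. Thus $\partial_t\chi_f$ and $\nabla\chi_f$ are bounded in terms of $E$, and so is the last integral. It vanishes for constant $Y$. Adding these relations proves (6.1). ∎

### Proof of Theorem 1

Uniqueness is Proposition 4.2. It suffices to construct the solution on an arbitrary interval $[0,T]$.

First let $0\le f_0\in C_c^\infty$. For large $j$, start the $j$-solution $f^j$ by Lemma 6.1. As long as $t\le T$ and $R_j(t)\le1$, inequality (6.1) with $\varepsilon=1$ gives
$$\int f^j\log^+f^j\le H,$$
where $H$ depends only on $T$, $E$ and $\int f_0\log^+f_0$. Proposition 3.3 then bounds the number of collisions. By (3.3) and (2.4), $R_j(t)\le C/j$, which is at most $\frac12$ for large $j$. For each such $j$, the entropy bound also gives a fixed time step in Lemma 6.1. By continuity of $R_j$, the solution $f^j$ extends to $[0,T]$ with these bounds.

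By Proposition 3.4 and (3.3), every norm $\|f^j\|_{k,[0,T]}$ is bounded uniformly in $j$. By Proposition 4.2, $(f^j)$ is Cauchy in $C([0,T];L^1_2)$ and for $\|\cdot\|_{1,[0,T]}$. The kernels converge boundedly and pointwise, so (2.4) shows that the gain and loss terms converge in $L^1$. The limit is a solution. By Fatou's lemma it satisfies (6.1) without $R_j$.

Now let $f_0$ be admissible. By truncation and mollification, choose $0\le f_0^i\in C_c^\infty$ with
$$f_0^i\to f_0\ \text{ in }L^1_{k_0},\qquad f_0^i\log^+f_0^i\to f_0\log^+f_0\ \text{ in }L^1.$$
Then $H_\varepsilon(f_0^i)\to H_\varepsilon(f_0)$. By (6.1) and Propositions 3.3 and 3.4, the corresponding solutions have bounded collision numbers and take values in one $2$-tight family. By Proposition 4.2 they converge, as above, to a solution with datum $f_0$. It again satisfies (6.1) without $R_j$.

Conservation and (a)–(c) now follow from (6.1) and Propositions 3.3, 3.4 and 4.2. ∎

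### Proof of Theorem 2

Smoothness is Proposition 5.1. The second assertion is a weak–strong uniqueness statement in the spirit of Lions [13].

Let $g$ be a mild solution with datum $f_0$. Put $a=\min(f,g)$, $p=|f-g|$ and $b=\min(b_f,b_g)$. Along almost every trajectory, $Da=Df$ a.e. where $a=f$, and $Da=Dg$ a.e. where $a=g$. The gain term is monotone, so
$$Da\ge Q_b(a,a)-Cf\big(Lp+\|p\|_0Lf\big).$$

Integrate against $w=\langle v\rangle^2$. Since $a\le f$, the term $Q_b(a,a)$ is integrable and contributes zero. The pointwise decay of $f$ gives $L(wf)\le C\langle v\rangle$, so $\int wfLp=\int pL(wf)\le C\|p\|_2$. Hence
$$\|p(t)\|_2=\|f(t)\|_2+\|g(t)\|_2-2\|a(t)\|_2\le2\big(\|f_0\|_2-\|a(t)\|_2\big)\le C\int_0^t\|p\|_2\,ds.$$
Gronwall's lemma gives $p=0$. ∎

### The entropy inequality for $Y\equiv1$

Write
$$H_\varepsilon(f)=\int f\log(f+\mu)-\int f\log\mu+\int\mu\log(1+f/\mu).$$
The middle term is conserved. As $\varepsilon\to0$, the first term decreases to $\int f\log f$. The last tends to zero by dominated convergence, since its integrand is at most $f$. Thus (6.1) gives

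$$\int f(t)\log f(t)+\frac14\int_0^t\mathcal D\,ds\le C\qquad\text{for all }t\ge0. \tag{6.2}$$

We will combine this with the elementary inequality

$$f\log^-f\le f\phi+e^{-\phi}\qquad(\phi\ge0). \tag{6.3}$$

## 7. Proof of Theorem 3

We use $\phi=|x-tv|^2$, as in the theory of finitely many hard spheres [12].

The continuity equation and the energy bound show that $\int|x|^2f(t)<\infty$, and hence $\int\phi f(t)<\infty$. Since $\phi^\#=|x|^2$, estimate (3.2) gives $\|\phi f\|_{0,[0,t]}<\infty$. Also $D\phi=0$ and
$$\phi'+\phi'_*-\phi-\phi_*=-2tq\le0\qquad\text{when }q\ge0.$$
By (2.4) we may therefore test the equation with $\phi$. This gives
$$\int|x|^2f^\#(t)\le\int|x|^2f_0.$$
Apply (6.3) to $f^\#(t)$ with the weight $|x|^2+|v|^2$, and use (6.2). It follows that $\int f\log^+f$ is bounded for all time. Thus $\{f^\#(t):t\ge0\}$ is uniformly integrable.

Let $I=[t_0,t_1]$ satisfy $N(I)\le1$. By Lemma 2.1 and (3.2), with a constant independent of $I$,
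$$N(I)\le C\int f^\#(t_1,z)\int_{\Gamma_I(z)}f^\#(t_1,z_*)\,dz_*\,dz.$$
Pairs with $|x|>R$ or $|y|>R$ contribute at most $CR^{-2}$. For the other pairs, $z_*\in\Gamma_I(z)$ forces $|u-v|\le(1+2R)/t_0$. For $R\ge1$ this confines $z_*$ to a set of measure at most $CR^6t_0^{-3}$.

Choose $R$ and then $t_0$ large. Then $N(I)\le1$ implies $N(I)\le\frac12$, whatever $t_1$ is. By continuity, $N([t_0,\infty))\le\frac12$.

The total number of collisions is therefore finite. Now (3.3) gives $\int_0^\infty\|\partial_tf^\#\|_2\,dt\le CE$, so $f^\#(t)$ converges in $L^1_2$. ∎

## 8. Proof of Theorem 4

### A rigidity lemma

**Lemma 8.1.** Let $\sigma_i\ge0$ solve $D\sigma_i=0$ on $[0,\infty)\times\mathbb T\times\mathbb R^3$. Suppose that the functions $\sigma_i(0)^2$ are uniformly integrable, are bounded in $L^1_2$, and have mass bounded away from zero. Suppose also that
$$\sigma_i'\sigma_{i*}'-\sigma_i\sigma_{i*}\to0\quad\text{locally in measure in }(t,x,v,u,n). \tag{8.1}$$
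Then a subsequence of $\sigma_i(0)^2$ converges in $L^1$ to a nonzero Maxwellian independent of $x$.

*Proof.* Pass to a subsequence with $\sigma_i(0)\rightharpoonup\sigma(0)$ in $L^2$. Let $\sigma$ be the corresponding free solution. The hypotheses bound $\int_{|v|\le R}\sigma_i(0)$ away from zero for some $R$, so $\sigma\ne0$.

By velocity averaging [10], for every $\psi\in L^2(\mathbb R^3)$,
$$\int\sigma_i\psi\,dv\to\int\sigma\psi\,dv\quad\text{in }L^2_{\rm loc}([0,\infty)\times\mathbb T). \tag{8.2}$$
Testing with products of functions of $(t,x,n)$, of $v$ and of $u$ shows that $\sigma_i\sigma_{i*}\to\sigma\sigma_*$ in distributions. The collision map gives the same for the primed products. Since $2\sigma_i\sigma_{i*}\le\sigma_i^2+\sigma_{i*}^2$, all these products are locally uniformly integrable. So (8.1) holds in $L^1_{\rm loc}$, and
$$\sigma'\sigma'_*=\sigma\sigma_*. \tag{8.3}$$

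*Claim: if $\sigma$ depends only on $v$, then $\sigma_i(0)\to\sigma$ strongly in $L^2$.*

Work on $0\le t\le1$. Put $a_i=e^{-|v|^2}\sigma_i$ and $a=e^{-|v|^2}\sigma$. The Gaussian factor makes $a_i'a_{i*}'-a_ia_{i*}$ tend to zero in $L^1$. Define the X-ray and Radon transforms in velocity by
$$\mathcal X_na(v_\perp)=\int_{\mathbb R}a(v_\perp+sn)\,ds,\qquad\mathcal R_na(s)=\int_{n^\perp}a(sn+w)\,dw,$$
where $v_\perp=v-(v\cdot n)n$. A collision exchanges the normal components of the velocities. Integrating in $u$ therefore gives

$$a_i(x,v)\int a_i(x+n,u)\,du-\mathcal X_na_i(x,v_\perp)\,\mathcal R_na_i(x+n,v\cdot n)\to0\quad\text{in }L^1. \tag{8.4}$$

By (8.3), the same expression vanishes identically for $a$.

Let $d_i=a_i-a$, and let $\hat d_i$ be its Fourier transform in $v$. The Fourier slice formula gives
$$\int_{S^2}\big(\|\mathcal X_nd_i\|_{L^2}^2+\|\mathcal R_nd_i\|_{L^2}^2\big)dn\le C\int|\hat d_i(\xi)|^2\big(|\xi|^{-1}+|\xi|^{-2}\big)d\xi.$$
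Integrate in $(t,x)$. The quantity $\iint|\hat d_i(t,x,\xi)|^2dt\,dx$ is uniformly bounded, and by (8.2) it tends to zero for each $\xi$. So the part $|\xi|\le K$ tends to zero by dominated convergence. The part $|\xi|>K$ is $O(1/K)$ by Plancherel's theorem.

Both transforms of $a_i$ therefore converge strongly in $L^2$. Their product in (8.4) converges in $L^1(dt\,dx\,dn;L^2(dv))$. Also $\int a_i\,du$ converges in $L^2$ to the positive constant $\int a\,du$. Hence (8.4) gives $a_i\to a$ in $L^1_{\rm loc}$.

Vitali's theorem now gives $\sigma_i\to\sigma$ in $L^2([0,1]\times\mathbb T\times\mathbb R^3)$. Free transport is an isometry, so the claim follows.

To finish, consider the sequence $\sigma(\cdot+i)$, $i\in\mathbb N$. By (8.3) it satisfies the hypotheses of the lemma. By Fourier series in $x$ and the Riemann–Lebesgue lemma, $\sigma(i)$ converges weakly to the spatial average $\bar\sigma(v)$. The claim, applied to this sequence, gives
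$$\|\sigma(0)-\bar\sigma\|_{L^2}=\|\sigma(i)-\bar\sigma\|_{L^2}\to0.$$
Thus $\sigma=\bar\sigma$, and the claim applies to the original sequence. Finally, a nonzero nonnegative function $F\in L^1_2(\mathbb R^3)$ with $F'F'_*=FF_*$ a.e. is a Maxwellian [5, Chapter 3]. Apply this to $F=\bar\sigma^2$. ∎

We now prove the theorem. By a Galilean transformation, assume that the total momentum is zero.

### Step 1: reduction to free transport

By (6.2) and (6.3), $\int f\log^+f$ is bounded for all time and $\int_0^\infty\mathcal D<\infty$. Proposition 3.3 and (3.3) give

$$\sup_{t\ge0}\big(N([t,t+2])+\|f\|_{1,[t,t+2]}\big)<\infty. \tag{8.5}$$

By Cauchy–Schwarz and (2.4), used with both $q_+$ and $q_-$,

$$\int_t^{t+2}\!\!\int|q|\,|f'f'_*-ff_*|\to0\qquad(t\to\infty). \tag{8.6}$$

Put $U=\mathbf 1_B*\rho$, so that $0\le U\le m$. The continuity equation and the divergence theorem give $DU=\int qf_*\,du\,dn$. Consequently $g=e^Uf$ satisfies

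$$Dg=e^U\int q_-\big(f'f'_*-ff_*\big)du\,dn,\qquad g'g'_*-gg_*=e^{U+U_*}\big(f'f'_*-ff_*\big). \tag{8.7}$$

Take any sequence $t_i\to\infty$. Let $\sigma_i$ be the free solution with datum $\sqrt{g(t_i)}$. By (8.6) and (8.7), $\sqrt{g(t_i+t)}-\sigma_i(t)\to0$ in $L^2$, locally uniformly in $t\ge0$, and (8.1) holds. By Lemma 8.1, along a subsequence,
$$g(t_i)\to c_0\mathcal M\quad\text{in }L^1,$$
where $c_0>0$ and $\mathcal M(v)$ is a Maxwellian of mass one.

Put $I_i=[t_i,t_i+2]$. By (8.6), (8.7) and the energy bound,

$$\|g-c_0\mathcal M\|_{0,I_i}\to0,\qquad\sup_{I_i}\big(\|f-\rho\mathcal M\|_1+\|\rho-c_0e^{-U}\|_{L^1(\mathbb T)}\big)\to0. \tag{8.8}$$

In particular, $\mathcal M$ has mean zero. Uniform integrability of $\rho(t_i)$ makes the functions $U(t_i)$ equicontinuous. Along a further subsequence, therefore, $\rho(t_i)\to\rho_\infty$ in $L^1$, with
$$\rho_\infty=c_0e^{-\mathbf 1_B*\rho_\infty},\qquad f(t_i)\to\rho_\infty\mathcal M\ \text{ in }L^1.$$

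### Step 2: no energy escapes to large velocities

The idea is that energy at large velocities would force the first moment to grow. Put
$$\Lambda=|v'|+|u'|-|v|-|u|,\qquad\mathcal B_R=\{|v|^2+|u|^2\le R^2\}.$$
By (2.1) and (8.8),
$$\int_{I_i}\mathcal C[ff_*\Lambda]\,dt=2\int|v|\big(f(t_i+2)-f(t_i)\big)\to0.$$

The contribution of $\mathcal B_R$ also tends to zero. Indeed, by (8.8) and (2.4) we may replace $ff_*$ there by $c_0^2e^{-U-U_*}\mathcal M\mathcal M_*$. The resulting integral vanishes, because $(v,u)\mapsto(-v',-u')$ preserves $q$, $\mathcal B_R$ and $\mathcal M\mathcal M_*$ and changes the sign of $\Lambda$.

Outside $\mathcal B_R$ we have $\Lambda\ge-\min(|v|,|u|)\ge-\sqrt2\,|v||u|/R$. Hence (2.4) and (8.5) give

$$\limsup_i\int_{I_i}\mathcal C\big[ff_*\Lambda_+\mathbf 1_{|v|>R}\big]dt\le C/R. \tag{8.9}$$

For a lower bound, call a collision *good* if $|u|\le1$ and $\frac12\le q/|v-u|\le\frac{\sqrt3}2$. In a good collision,
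$$|v'-u|+|u'-u|=\sqrt{|v-u|^2-q^2}+q\ge\tfrac43|v-u|.$$
So $\Lambda\ge\frac13|v-u|-4\ge|v|/4$ when $|v|\ge52$.

Let $L^\circ$ be $L$ restricted to good collisions. Below, $c>0$ denotes constants independent of $i$, $z$ and $R$. For $|v|\ge52$ we have $L^\circ\mathcal M\ge c|v|$. Let $J\subset I_i$ have length $1/|v|$. By Lemma 2.1 and (8.8), for large $i$,
$$\int_J(L^\circ f)^\#dt\ge e^{-m}\int_J\big(c_0L^\circ\mathcal M-L|g-c_0\mathcal M|\big)^\#dt\ge c.$$

By (3.1) and (8.5), $f^\#(t,z)\ge cf^\#(s,z)$ whenever $s,t\in I_i$ and $0\le t-s\le2/|v|$. So for two consecutive intervals $J,J'\subset I_i$ of length $1/|v|$,
$$\int_{J'}(fL^\circ f)^\#dt\ge c|v|\int_Jf^\#dt.$$
Sum over consecutive intervals covering $[t_i,t_i+1]$, multiply by $|v|/4$, and integrate over $|v|>R\ge52$. Comparison with (8.9) gives
$$\limsup_i\int_{t_i}^{t_i+1}\!\!\int_{|v|>R}|v|^2f\le C/R.$$

Together with (8.8) and conservation of energy, this shows that $m\int|v|^2\mathcal M=\int|v|^2f_0$. Thus $\mathcal M=\mathcal M_0$. Convergence in $L^1$ together with convergence of the energy gives
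$$f(t_i)\to\rho_\infty\mathcal M_0\in\mathcal E\quad\text{in }L^1_2.$$
The sequence $(t_i)$ was arbitrary, so $\operatorname{dist}_{L^1_2}(f(t),\mathcal E)\to0$.

### Step 3: uniqueness of the equilibrium at moderate density

Let $\rho=c_0e^{-\mathbf 1_B*\rho}$ have mean $\bar\rho=m\ell^{-3}$, and put $\lambda=|B|\bar\rho$. Jensen's inequality gives $\bar\rho\ge c_0e^{-\lambda}$, so $\rho\le c_0\le\bar\rho e^\lambda$.

The Fourier transform of $\mathbf 1_B/|B|$ is $3(\sin s-s\cos s)/s^3$, where $s=|\xi|$. Its minimum is $-0.086\ldots>-\frac18$. Therefore

$$\frac{\|\rho-\bar\rho\|_{L^2}^2}{\bar\rho e^\lambda}\le\int(\rho-\bar\rho)\log\frac\rho{\bar\rho}=-\int(\rho-\bar\rho)\,\mathbf 1_B*(\rho-\bar\rho)\le\frac{|B|}8\|\rho-\bar\rho\|_{L^2}^2.$$

If the packing fraction is at most $1/5$, then $\lambda\le8/5$ and $\lambda e^\lambda<8$. This forces $\rho=\bar\rho$, so $\mathcal E=\{\bar\rho\mathcal M_0\}$. ∎

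## References

1. L. Arkeryd, On the Enskog equation with large initial data, *SIAM J. Math. Anal.* 21 (1990), 631–646.
2. L. Arkeryd and C. Cercignani, Global existence in $L^1$ for the Enskog equation and convergence of the solutions to solutions of the Boltzmann equation, *J. Stat. Phys.* 59 (1990), 845–867.
3. H. van Beijeren and M. H. Ernst, The modified Enskog equation, *Physica* 68 (1973), 437–456.
4. C. Cercignani, Small data existence for the Enskog equation in $L^1$, *J. Stat. Phys.* 51 (1988), 291–297.
5. C. Cercignani, R. Illner and M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
6. F. Charles, Z. Chen and F. Golse, Local conservation laws and entropy inequality for kinetic models with delocalized collision integrals, arXiv:2412.16646.
7. R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, *Ann. of Math.* 130 (1989), 321–366.
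8. M. J. Esteban and B. Perthame, On the modified Enskog equation for elastic and inelastic collisions. Models with spin, *Ann. Inst. H. Poincaré C* 8 (1991), 289–308.
9. M. Friesen, B. Rüdiger and P. Sundar, On uniqueness and stability for the Enskog equation, arXiv preprint, April 2020.
10. F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988), 110–125.
11. S.-Y. Ha, Lyapunov functionals for the Enskog–Boltzmann equation, *Indiana Univ. Math. J.* 54 (2005), 997–1014.
12. R. Illner, On the number of collisions in a hard sphere particle system in all space, *Transport Theory Statist. Phys.* 18 (1989), 71–86.
13. P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, *J. Math. Kyoto Univ.* 34 (1994).
14. X. Lu, Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation, *J. Stat. Phys.* 96 (1999), 765–796.
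15. S. Mischler and B. Wennberg, On the spatially homogeneous Boltzmann equation, *Ann. Inst. H. Poincaré C* 16 (1999), 467–501.
16. OpenAI, Nonuniqueness with local conservation for the hard-sphere Boltzmann equation, preprint, October 2026, github.com/openai/math.
17. J. Polewczak, Global existence in $L^1$ for the modified nonlinear Enskog equation in $\mathbb R^3$, *J. Stat. Phys.* 56 (1989); Global existence in $L^1$ for the generalized Enskog equation, *J. Stat. Phys.* 59 (1990).
18. P. Résibois, H-theorem for the (modified) nonlinear Enskog equation, *J. Stat. Phys.* 19 (1978), 593–609.
19. G. Toscani and N. Bellomo, The Enskog–Boltzmann equation in the whole space $\mathbb R^3$: some global existence, uniqueness and stability results, *Comput. Math. Appl.* 13 (1987).
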